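\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calB}{\mathcal{B}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Cnt}{Cnt}
\DeclareMathOperator{\polylog}{polylog}

\title{An Optimal Separation of Monotone Circuits and Monotone Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit Boolean functions of $N$ variables that have monotone circuits of polynomial size but require monotone formulas of size $2^{\Omega(N)}$, and hence monotone depth $\Omega(N)$. Up to the hidden constants, no monotone function is harder than this. The result removes the polylogarithmic loss in the exponent of the previous best separation [de Rezende et al.~'20], and it extends to monotone switching networks and to monotone span programs in characteristic~$2$. The construction resembles hardness condensation by recycling of variables [Razborov~'16; Berkholz and Nordstr\"om~'16], but it reduces the number of constraints of a pebbling formula as well as the number of variables.
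\end{abstract}

\section{Introduction}
\label{sec:intro}

A circuit can use the value of a gate many times, whereas a formula has to compute it anew each time. How much this reuse is worth is one of the basic questions of complexity theory. For general circuits it amounts to the problem of $\mathsf{P}$ versus $\mathsf{NC}^1$, which is wide open. For \emph{monotone} circuits, which have only AND and OR gates, unconditional separations are known, and one can hope to determine exactly how large the gap can be.

\subsection{Monotone Size and Depth}

Every monotone function of $N$ variables has a monotone formula of size $O(2^N)$ and depth $O(N)$. The question is how close to these bounds one can get with a function in $\mathsf{mP}$, the class of functions with monotone circuits of polynomial size.

Karchmer and Wigderson~\cite{KW90} gave the first superpolynomial separation by proving that graph connectivity requires monotone depth $\Omega(\log^2 N)$. Raz and McKenzie~\cite{RM99} obtained a depth lower bound $N^{\Omega(1)}$ for a function in $\mathsf{mP}$, and G\"o\"os and Pitassi~\cite{GP18} raised this to $\Omega(\sqrt N)$. Exponential lower bounds for functions in $\mathsf{mP}$ were then extended to the stronger model of monotone span programs~\cite{RPRC16,PR18}. To our knowledge, the largest separation so far is due to de~Rezende, Meir, Nordstr\"om, Pitassi, Robere, and Vinyals~\cite{dRMNPRV20}, who showed that a function in $\mathsf{mP}$ requires monotone formulas of size $2^{\Omega(N/\polylog N)}$.

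If one does not insist on small monotone circuits, then the optimal bound is known: Pitassi and Robere~\cite{PR17} proved that an explicit function in $\mathsf{NP}$ requires monotone formulas of size $2^{\Omega(N)}$. These results leave open whether such a strongly exponential lower bound can hold inside $\mathsf{mP}$, or whether polynomial monotone size always implies sublinear monotone depth.

\subsection{Lifting and Hardness Condensation}

Most of the results above are proved by \emph{lifting}. One turns an unsatisfiable formula into a monotone function with at least one input for every clause. Short, narrow resolution refutations of the formula yield small monotone circuits, and lower bounds on depth or Nullstellensatz degree yield lower bounds for monotone formulas. For separations within $\mathsf{mP}$ the standard choice is a \emph{pebbling formula}, and this choice forces a loss. A pebbling formula of bounded width with $n$ clauses can be refuted in depth $O(n/\log n)$, for the same reason that circuits of size $n$ can be rebuilt in depth $O(n/\log n)$~\cite{PV76,DT85}. To reach the optimal bound, a short refutation has to use each constraint many times.

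\emph{Hardness condensation} is a way of making a formula smaller while keeping it hard. Razborov~\cite{Raz16} replaced the variables of a formula by exclusive ors over a much smaller pool of recycled variables, chosen according to an expander. Berkholz and Nordstr\"om~\cite{BN16} applied this to pebbling formulas in general resolution. They showed that the variables in a narrow clause have a small closure, outside of which the expander can be peeled, so that narrow proofs gain almost nothing from the recycling. Condensation has since given further trade-offs~\cite{FPR22}, and it has recently been used to remove logarithmic factors from a trade-off for resolution over parities~\cite{LZ26}.

Substitution of this kind does not reduce the number of clauses, however, and so it does not reduce the number of inputs of the lifted function. The same obstacle was faced in the work on supercritical size-depth trade-offs for monotone circuits~\cite{dRFJNP25,GMRS25}. Those papers show that \emph{small} circuits may have to be very deep. They do not give linear depth lower bounds for circuits of unrestricted size.

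\subsection{Our Contribution}

We prove that monotone circuits and monotone formulas are as far apart as they can be.

\begin{theorem}
\label{thm:main}
There is a family of monotone functions $f_N\colon\{0,1\}^N\to\{0,1\}$ such that
\begin{enumerate}
\item $f_N$ is computed by a monotone circuit of size $N^{O(1)}$, and
\item every monotone span program for $f_N$ over a field of characteristic~$2$ has size $2^{\Omega(N)}$.
\end{enumerate}
In particular, $f_N$ requires monotone formulas and monotone switching networks of size $2^{\Omega(N)}$, and monotone circuits of depth $\Omega(N)$.
\end{theorem}

\subsection{Techniques}

Our construction can be viewed as a pebbling formula whose clauses are recycled along with its variables. There are three steps.

First, we take the pebbling formula on many consecutive layers of an expander with $m$ nodes, and let all variables belonging to one node share a single \emph{counter}. All clauses of that node then merge into one equation of constant degree over a field of size $m^{O(1)}$. The result is a form of local search on a graph~\cite{LTT89}, related to the house-sitting principle~\cite{CEI96,Bus98}. Using closures and peeling as in~\cite{BN16}, we show that a Nullstellensatz refutation must multiply together functions of $\Omega(m)$ different counters. The algebraic part of this argument follows the local reduction method of Alekhnovich and Razborov~\cite{AR03}, with variables substituted for variables as in~\cite{CdRNPR23}.

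Second, a counter takes up $\Theta(\log m)$ bits, so we must make it cost degree $\Omega(\log m)$ to learn anything about it. We store the counter as a quotient $y/\lambda$, where $\lambda$ lists the falsified clauses of a hard unsatisfiable formula on $O(\log m)$ variables. The denominator is never zero, but low-degree polynomials cannot tell.

Third, we replace each field equation by $O(\log m)$ tests on exclusive ors of overlapping sets of variables. This uses the Chudnovsky--Chudnovsky theorem on multiplication in finite fields~\cite{CC88}, in a way suggested by the use of algebraic geometry codes in~\cite{Rub18}. When each variable is XOR-shared between two players, a test contributes a constant number of inputs to the monotone function, however long its parities are.

The lower bound then follows from Razborov's rank method~\cite{Raz90,Gal01}. Lifting Nullstellensatz degree through this method is the approach of~\cite{PR17,PR18,dRMNPRV20}. Since we need a gadget that commutes with parities, we estimate the ranks with the lemma of Croot, Lev, and Pach~\cite{CLP17} instead.

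Our circuits have size a large polynomial, which we have not tried to optimize. Some ingredients are chosen probabilistically, so we make no claim of uniformity.

\subsection{Organization of This Paper}

Section~\ref{sec:prelims} contains definitions and the results that we quote. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from a hardness condensation lemma, whose proof occupies Section~\ref{sec:condensation}. Section~\ref{sec:conclusion} lists some open problems, and Appendix~\ref{app} supplies three routine proofs.

\section{Preliminaries}
\label{sec:prelims}

Monotone circuits have AND and OR gates of fan-in two, and the size of a formula is its number of leaves. We identify an input to a monotone function with the set of variables that it makes true. A \emph{monotone span program} of size $s$ over a field consists of vectors $v_1,\dots,v_s$, each labelled by a variable, and a nonzero target vector. It accepts an input if the target is in the span of the vectors whose labels are true. Monotone formulas with $s$ leaves and monotone (undirected) switching networks with $s$ edges can be converted to monotone span programs of size $s$ over any field~\cite{KW93}.

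A \emph{measure} on a finite set $X$ is a function $\mu\colon X\to\F_2$. For $g\colon X\to\F_2$ we write $\mu(g)=\sum_x\mu(x)g(x)$. Every linear functional on the space of such functions $g$ is given by a measure. The \emph{degree} of a function $\F_2^n\to\F_2$ is that of its multilinear representation.

\begin{definition}[Parity system]
A \emph{parity system} over $n$ variables is a list of constraints $(L_j,P_j)$, where $L_j\colon\F_2^n\to\F_2^4$ is linear and $P_j\subseteq\F_2^4$. An assignment $z$ \emph{satisfies} constraint $j$ if $L_j(z)\in P_j$, and \emph{violates} it otherwise. The constraint \emph{mentions} the variables on which $L_j$ depends.
\end{definition}

Thus a constraint is a predicate of at most four parities, which may be long and may overlap. We need one notion of easiness and one of hardness for such systems. The first is a compressed form of a narrow resolution refutation.

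\begin{definition}[Refutation]
\label{def:refutation}
A \emph{refutation} of length $s$ and width $w$ is a sequence of partial assignments $\rho_1,\dots,\rho_s$, with $\rho_s$ empty, that has the following property. For each $i$ there is a set $V_i\supseteq\dom\rho_i$ of at most $w$ variables such that every extension of $\rho_i$ to $V_i$ either violates a constraint mentioning only variables in $V_i$ or extends some $\rho_{i'}$ with $i'<i$.
\end{definition}

The second is the usual dual certificate for Nullstellensatz degree~\cite{Bus98}.

\begin{definition}[Design]
Let $I_j$ be the indicator function of the assignments that violate constraint~$j$. A \emph{design} of degree $D$ is a measure $\xi$ on $\F_2^n$ such that $\xi(1)=1$ and $\xi(I_j\,p)=0$ for all $j$ and all $p$ of degree at most $D$.
\end{definition}

We use two theorems as black boxes.

\begin{theorem}[\cite{AR03}]
\label{thm:AR}
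There is a constant $\gamma>0$ such that, with probability $1-o(1)$, a random $3$-CNF formula with $\ell$ variables and $6\ell$ clauses has no polynomial calculus refutation of degree at most $\gamma\ell$ over $\F_2$.
\end{theorem}

\begin{corollary}
\label{cor:shell}
For all large $\ell$ there are functions $Q_1,\dots,Q_{6\ell}\colon\F_2^\ell\to\F_2$ of degree at most $3$ with no common zero, and a measure $\eta$ on $\F_2^\ell$, such that $\eta(1)=1$ and $\eta(Q_i\,p)=0$ for all $i$ and all $p$ of degree at most $\gamma\ell-3$.
\end{corollary}

\begin{proof}
Since $2\cdot(7/8)^6<1$, the random formula is also unsatisfiable with probability $1-o(1)$. Fix a formula with both properties, and let $Q_i$ indicate that its $i$th clause is false. An identity $1=\sum_iQ_ip_i$ with $\deg p_i\le\gamma\ell-3$ would give a refutation of degree at most $\gamma\ell$. So $1$ is outside the span of the functions $Q_i\,p$, and some linear functional separates it from that span.
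\end{proof}

\begin{theorem}[\cite{CC88}; see also \cite{STV92,Bal99}]
\label{thm:CC}
For every $b$ there are $R=O(b)$ pairs of $\F_2$-linear forms $\varphi_i,\psi_i\colon\F_{2^b}\to\F_2$ and elements $\omega_i\in\F_{2^b}$ such that
\[
xy=\sum_{i=1}^R\varphi_i(x)\,\psi_i(y)\,\omega_i\qquad\text{for all }x,y\in\F_{2^b}.
\]
\end{theorem}

Finally, we record a consequence of the Croot--Lev--Pach lemma~\cite{CLP17}, which is proved in Appendix~\ref{app}.

\begin{lemma}
\label{lem:CLP}
Let $0\le D\le n$, and let $\zeta$ be a measure on $\F_2^n$ with $\zeta(p)=0$ for all $p$ of degree at most~$D$. Then the matrix $\bigl(\zeta(a+a')\bigr)_{a,a'\in\F_2^n}$ has rank at most $2^{n+1}\exp\bigl(-D^2/(2n)\bigr)$ over $\F_2$.
\end{lemma}

\section{Proof of Main Theorem}
\label{sec:main}

The technical core of the paper is the following lemma, which we prove in Section~\ref{sec:condensation}.

\begin{lemma}[Hardness condensation lemma]
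\label{lem:condensation}
For every large enough $m$ there is a parity system with $n=\Theta(m\log m)$ variables and $O(n)$ constraints that has
\begin{itemize}
\item a refutation of length $m^{O(1)}$ and width $O(\log m)$, and
\item a design of degree $\Omega(n)$.
\end{itemize}
\end{lemma}

To pass to monotone functions, consider a parity system with $n$ variables and $K$ constraints. We introduce $16K$ Boolean inputs, indexed by the pairs $(j,x)\in[K]\times\F_2^4$. For $a,a'\in\F_2^n$ let
\begin{equation}
X_a=\bigl\{(j,L_j(a)):j\in[K]\bigr\},\qquad
Y_{a'}=\bigl\{(j,x):x+L_j(a')\in P_j\bigr\}.
\end{equation}
By linearity of $L_j$,
\begin{equation}
\label{eq:KW}
(j,x)\in X_a\setminus Y_{a'}\iff x=L_j(a)\text{ and }a+a'\text{ violates constraint }j.
\end{equation}
A function \emph{separates} two sets $A,A'\subseteq\F_2^n$ if it accepts $X_a$ for all $a\in A$ and rejects $Y_{a'}$ for all $a'\in A'$. When $A=A'=\F_2^n$ we call it a \emph{separator} for the system.

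The upper bound is the standard conversion of DAG-like protocols to circuits~\cite{Raz95,Sok17,GGKS20}.

\begin{lemma}
\label{lem:upper}
A parity system with a refutation of length $s$ and width $w$ has a separator computed by a monotone circuit of size $O(s\cdot4^w)$.
\end{lemma}

\begin{proof}
Identify a partial assignment with the set of its total extensions. By induction on $i$, we build a gate separating $\sigma$ and $\sigma'$ for each pair of assignments to $\dom\rho_i$ with $\sigma+\sigma'=\rho_i$.

Let $\tau$ and $\tau'$ be extensions of $\sigma$ and $\sigma'$ to $V_i$, so that $\tau+\tau'$ extends $\rho_i$. If $\tau+\tau'$ violates a constraint $j$ mentioning only variables in $V_i$, then the input $(j,L_j(\tau))$ separates $\tau$ and $\tau'$ by~\eqref{eq:KW}. Otherwise $\tau+\tau'$ extends an earlier $\rho_{i'}$, and the gate built for the restrictions of $\tau$ and $\tau'$ to $\dom\rho_{i'}$ separates them. In both cases call the separating node $g_{\tau,\tau'}$. Then $\bigvee_\tau\bigwedge_{\tau'}g_{\tau,\tau'}$ separates $\sigma$ and $\sigma'$.

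Each pair $(\tau,\tau')$ arises from at most one pair $(\sigma,\sigma')$, so step $i$ adds $O(4^w)$ gates. Since $\rho_s$ is empty, the last gate is a separator.
\end{proof}

\begin{lemma}
\label{lem:lower}
Suppose that a parity system over $n$ variables has a design of degree $D\le n$. Then every monotone span program in characteristic~$2$ that computes a separator has size at least $\frac12\exp\bigl(D^2/(2n)\bigr)$.
\end{lemma}

\begin{proof}
Let $\xi$ be the design. Define $2^n\times2^n$ matrices over $\F_2$ by
\[
A(a,a')=\xi(a+a'),\qquad A_j(a,a')=\xi(a+a')\,I_j(a+a').
\]
The diagonal entries of $A^2$ equal $\xi(1)=1$. In the entry $\sum_x\xi(a+x)\xi(x+a')$ with $a\ne a'$, the terms for $x$ and $x+a+a'$ cancel. Hence $A^2$ is the identity and $A$ has rank $2^n$. By Lemma~\ref{lem:CLP} applied to the pointwise product of $\xi$ and $I_j$, each $A_j$ has rank at most $2^{n+1}\exp(-D^2/(2n))$. These ranks are the same over every extension field.

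Let the span program have vectors $v_1,\dots,v_s$, and let $v_i$ be labelled by $(j_i,x_i)$. Since $X_a$ is accepted, the target can be written as $\sum_ic_i(a)v_i$, where $c_i(a)=0$ unless the label of $v_i$ is in $X_a$. Since $Y_{a'}$ is rejected, there is a linear functional that maps the target to $1$ and vanishes on all vectors with labels in $Y_{a'}$. Let $c_i'(a')$ be its value on $v_i$. Then
\[
\sum_{i=1}^s c_i(a)\,c_i'(a')=1\qquad\text{for all }a,a'.
\]
By~\eqref{eq:KW}, the $i$th term is zero unless $a+a'$ violates constraint $j_i$. Therefore
\[
A(a,a')=\sum_{i=1}^s c_i(a)\,A_{j_i}(a,a')\,c_i'(a').
\]
The $i$th summand is the matrix $A_{j_i}$ with its rows and columns rescaled. Comparing ranks, we get $2^n\le s\cdot2^{n+1}\exp(-D^2/(2n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a large $N$, choose $m=\Theta(N/\log N)$ so that the system in Lemma~\ref{lem:condensation} has at most $N/16$ constraints. It has $n=\Theta(N)$ variables. Let $f_N$ be the function computed by the circuit in Lemma~\ref{lem:upper}, padded with unused inputs. This circuit has size $m^{O(1)}\cdot4^{O(\log m)}=N^{O(1)}$. Since $f_N$ is a separator, Lemma~\ref{lem:lower} with $D=\Omega(n)$ gives the lower bound $2^{\Omega(N)}$ for span programs.

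The bounds for formulas and switching networks follow from the simulations in Section~\ref{sec:prelims}. The bound on depth follows because a circuit of depth $d$ unfolds into a formula with at most $2^d$ leaves.
\end{proof}

Note that the exponent in Lemma~\ref{lem:lower} is $D^2/n$, while the number of inputs is $16K$. This is why the degree has to be linear both in the number of variables and in the number of constraints.

\section{Hardness Condensation}
\label{sec:condensation}

We now prove Lemma~\ref{lem:condensation}. We begin with the graphs that govern the recycling.

\begin{definition}[Expander]
Let $H$ be a directed graph on $[m]$ in which every node $v$ has a set $\Gamma(v)$ of exactly $12$ out-neighbours, with loops allowed. Write $\Gamma(S)=\bigcup_{v\in S}\Gamma(v)$. We call $H$ an \emph{$r$-expander}, where $r\le m$, if $|\Gamma(S)|\ge10|S|$ whenever $|S|\le r$.
\end{definition}

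The \emph{scope} of a node $v$ is the set $\{v\}\cup\Gamma(v)$. For $W\subseteq[m]$, let $T(W)$ be the set of nodes whose scope is contained in $W$. We say that $W$ is \emph{closed} if every node outside $T(W)$ has at most $4$ out-neighbours in $W$. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}
\label{lem:expander}
There is a constant $\varepsilon>0$ such that $\lfloor\varepsilon m\rfloor$-expanders on $[m]$ exist for all large $m$.
\end{lemma}

\begin{lemma}[Closure lemma]
\label{lem:closure}
Every set $S\subseteq[m]$ has a smallest closed superset, called its \emph{closure}. If $H$ is an $r$-expander with $r\ge2$ and $|S|\le r$, then the closure has size at most $5|S|$.
\end{lemma}

Outside a closed set, every node can be given a private out-neighbour. It will be important that one ordering works for all closed subsets of a given set at the same time.

\begin{lemma}[Peeling lemma]
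\label{lem:peeling}
Let $H$ be an $r$-expander and let $|W|\le r$. There is a bijection $\pos\colon W\to\{1,\dots,|W|\}$ with the following property. For every closed $W'\subseteq W$ there is an injection
\[
\kappa\colon T(W)\setminus T(W')\to W\setminus W'
\]
such that $\kappa(v)\in\Gamma(v)$ and $\pos(\kappa(v))>\pos(v)$ for all $v$.
\end{lemma}

\begin{proof}
Every nonempty $S\subseteq T(W)$ satisfies $|\Gamma(S)\setminus S|\ge9|S|$, and so contains a node with at most $3$ out-neighbours in $S$. Starting from $S=T(W)$, repeatedly remove such a node. Number the nodes of $T(W)$ in the reverse order of removal, and number the rest of $W$ after them. Then each $v\in T(W)$ has at most $3$ out-neighbours $v'$ with $\pos(v')\le\pos(v)$.

Let $W'\subseteq W$ be closed. For each $v\in T(W)\setminus T(W')$, delete the edges to those out-neighbours and also the at most $4$ edges into $W'$. Any set $S$ of such nodes retains at least $10|S|-7|S|\ge|S|$ out-neighbours. Hall's theorem gives $\kappa$.
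\end{proof}

Consider the layered graph with vertices $(v,t)\in[m]\times\{0,\dots,M\}$, in which the predecessors of $(v,t)$ for $t<M$ are the vertices $(v',t+1)$ with $v'\in\Gamma(v)$. Its pebbling formula has a variable $x_{v,t}$ for each vertex. It states that every $x_{v,M}$ is true, that truth propagates from the predecessors of a vertex to the vertex itself, and that $x_{1,0}$ is false. We condense this formula by substituting the statement $s_v\ne t$ for $x_{v,t}$, where a single variable $s_v$ is recycled for all $t$. Grouping the clauses by node, we obtain the following system.

\begin{definition}[Counter system]
Let $\Sigma=\{*,0,1,\dots,M\}$. The system $\Cnt(H,M)$ has variables $s_1,\dots,s_m\in\Sigma$ and the following $m+1$ constraints.
\begin{description}
\item[Start] $s_1=0$. The scope of this constraint is $\{1\}$.
\item[Step $v$] Either $s_v=*$, or else $s_v<M$ and $s_{v'}=s_v+1$ for some $v'\in\Gamma(v)$. The scope of this constraint is the scope of $v$.
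\end{description}
\end{definition}

The system is refuted by following the counter from node $1$ until it overflows. The next lemma shows that it nevertheless looks satisfiable to functions of a small linear number of variables.

\begin{lemma}[Main technical lemma]
\label{lem:technical}
Let $H$ be an $r$-expander on $[m]$ with $r\ge70$, let $M\ge m^2$, and put $d=\lfloor r/5\rfloor-14$. There is a measure $\mu$ on $\Sigma^m$ with $\mu(1)=1$ and the following property. Let $C$ be a constraint of $\Cnt(H,M)$. Suppose that $g\colon\Sigma^m\to\F_2$ vanishes whenever $C$ is satisfied, and depends only on the scope of $C$ and at most $d$ other variables. Then $\mu(g)=0$.
\end{lemma}

\begin{proof}
Let $\calW$ be the family of closed sets that contain node $1$ and have size at most $r$. For $W\in\calW$, let $\Sol(W)\subseteq\Sigma^W$ consist of the assignments that satisfy Start and all constraints Step~$v$ with $v\in T(W)$.

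A \emph{monomial} is a product of indicator functions $\prod_{v\in S}[s_v=t_v]$, where $S\subseteq[m]$ and each $t_v$ is a number, that is, $t_v\neq *$. It is \emph{over $W$} if $S\subseteq W$, and its \emph{closure} is the closure of $S\cup\{1\}$. The monomials over $W$ form a basis for the functions on $\Sigma^W$. If $W\in\calW$, then each of them has a closure that belongs to $\calW$ and is contained in $W$.

We define $\mu$ on the monomials with closure $W\in\calW$ by induction on $|W|$, extending linearly as we go. We maintain the following invariant.
\begin{itemize}
\item[$(\star)$] There is a measure $\mu_W$ on $\Sigma^W$ that agrees with $\mu$ on all monomials over $W$. It is supported on assignments in $\Sol(W)$ whose numerical values are all at most $|W|^2$.
\end{itemize}
The smallest member of $\calW$ is $\{1\}$. For this set we take the measure supported on the single assignment $s_1=0$, which gives $\mu(1)=1$.

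Now let $W\in\calW$ with $|W|\ge2$. Call a monomial over $W$ \emph{old} if its closure is a proper subset of $W$. The value of $\mu$ is already defined on old monomials. Take $\pos$ from Lemma~\ref{lem:peeling}, put $h=(|W|-1)^2$, and consider the box
\begin{equation}
\calB=\prod_{v\in W}\{*,0,1,\dots,h+\pos(v)\}.
\end{equation}
All numerical values in $\calB$ are at most $h+|W|\le|W|^2\le M$.

\begin{claim}
\label{claim:extend}
If a sum $g$ of old monomials vanishes on $\Sol(W)\cap\calB$, then $\mu(g)=0$.
\end{claim}

We postpone the proof of the claim. It says that $\mu$ induces a well-defined linear functional on the restrictions to $\Sol(W)\cap\calB$ of sums of old monomials. Extend this functional to all functions on $\Sol(W)\cap\calB$, and let $\mu_W$ be the corresponding measure. Define $\mu$ to agree with $\mu_W$ on the monomials with closure $W$. This establishes $(\star)$ for $W$ and completes the induction.

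Set $\mu$ to zero on all remaining monomials, so that it becomes a measure on $\Sigma^m$. Let $C$ and $g$ be as in the lemma. Node $1$, the scope of $C$, and the other variables of $g$ form a set of size at most $d+14$. By Lemma~\ref{lem:closure}, the closure $W$ of this set has size at most $r$ and so belongs to $\calW$. Every assignment in $\Sol(W)$ satisfies $C$, and therefore $\mu(g)=\mu_W(g)=0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:extend}]
An old monomial that vanishes on $\calB$ involves a value larger than $h$, so $\mu$ maps it to zero by $(\star)$. We may therefore discard such monomials and work only with monomials that do not vanish on $\calB$. Order these by their \emph{weight} $\sum_{v\in S}\pos(v)$, breaking ties in some fixed way.

Suppose that the claim fails. Choose a counterexample $g$ whose largest monomial $\mathfrak m$ is as small as possible, and let $W'\subsetneq W$ be the closure of $\mathfrak m$. Let $\calB'$ be the projection of $\calB$ to $W'$, and take $\kappa$ from Lemma~\ref{lem:peeling}.

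We extend each $s\in\calB'$ to an assignment $\pi(s)$ on $W$ by going through the nodes $v'\in W\setminus W'$ in order of increasing position. If $v'=\kappa(v)$ for some $v$, we set $s_{v'}=s_v+1$, with the convention $*+1=*$. Otherwise we set $s_{v'}=*$. Since $\kappa$ is injective and increases positions, this is well defined and $\pi(s)\in\calB$. The extension satisfies Step~$v$ for every $v\in T(W)\setminus T(W')$. Hence
\begin{equation}
\label{eq:extension}
\pi\bigl(\Sol(W')\cap\calB'\bigr)\subseteq\Sol(W)\cap\calB.
\end{equation}

Each new coordinate of $\pi(s)$ is either always $*$, or has the form $s_v+i$ for a fixed integer $i$ and a fixed node $v\in W'$ of smaller position. Thus composition with $\pi$ leaves monomials over $W'$ unchanged. It turns any other monomial into a function on $\calB'$ that is either zero or a monomial over $W'$ of smaller weight. It follows that $g\circ\pi$ agrees on $\calB'$ with a sum $g'$ of monomials over $W'$ whose largest monomial is again $\mathfrak m$. All monomials of $g'$ are old.

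By~\eqref{eq:extension}, $g'$ vanishes on $\Sol(W')\cap\calB'$. This set contains the support of $\mu_{W'}$, because $|W'|^2\le h$, and so $\mu(g')=0$. It also contains the projection of $\Sol(W)\cap\calB$, and so $g'$ vanishes on $\Sol(W)\cap\calB$. But then $g+g'$ is a counterexample all of whose monomials are smaller than $\mathfrak m$, which is a contradiction.
\end{proof}

It remains to encode the counter system as a parity system, using $O(\log m)$ variables and constraints per node and gaining a factor $\Omega(\log m)$ in degree.

\begin{proof}[Proof of Lemma~\ref{lem:condensation}]
Let $\ell=\lceil\log_2m\rceil$, $b=6\ell$, $q=2^b$, and $M=q-3\ge m^2$. Fix an expander $H$ from Lemma~\ref{lem:expander}, and let $\mu$ and $d=\Omega(m)$ be given by Lemma~\ref{lem:technical}. Identify $\F_q$ with $\F_2^b$ by choosing a basis.

\paragraph{Counters as field elements.}
Let $\alpha$ generate the multiplicative group of $\F_q$, and let $\beta=1+\alpha^{-1}$. The elements $\alpha^t+\alpha^{-1}$ are distinct and nonzero for $0\le t\le M$, and $\alpha^{M+1}+\alpha^{-1}=0$. We represent $*$ by $0\in\F_q$, and the number $t$ by
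\[
\theta_t=(\alpha^t+\alpha^{-1})^{-1}.
\]
The polynomial $P(s,s')=s'(\alpha+\beta s)+s$ satisfies
\begin{equation}
\label{eq:successor}
P(\theta_t,s')=\theta_t\bigl(s'(\alpha^{t+1}+\alpha^{-1})+1\bigr).
\end{equation}
Hence $P(\theta_t,s')=0$ if and only if $t<M$ and $s'=\theta_{t+1}$. Under this representation, Start and Step~$v$ are equivalent to the equations
\begin{equation}
\label{eq:field}
s_1+\theta_0=0\qquad\text{and}\qquad s_v\prod_{v'\in\Gamma(v)}P(s_v,s_{v'})=0,
\end{equation}
respectively. From now on we regard $\mu$ as a measure on $\F_q^m$, supported on vectors that represent elements of $\Sigma^m$.

\paragraph{Hiding the counters.}
Take $Q_1,\dots,Q_b$ and $\eta$ from Corollary~\ref{cor:shell}, and put $e=\lfloor\gamma\ell\rfloor-3$. View $Q=(Q_1,\dots,Q_b)$ as a map from $\F_2^\ell$ to $\F_q\setminus\{0\}$. Each node $v$ gets Boolean variables encoding $u_v\in\F_2^\ell$ and $\lambda_v,y_v\in\F_q$. The intention is that $\lambda_v=Q(u_v)$ and $s_v=y_v/\lambda_v$. Clearing denominators in~\eqref{eq:field} gives the expressions
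\begin{equation}
E_0=y_1+\theta_0\lambda_1,\qquad
E_v=y_v\prod_{v'\in\Gamma(v)}\bigl(y_{v'}(\alpha\lambda_v+\beta y_v)+y_v\lambda_{v'}\bigr)\quad(v\in[m]).
\end{equation}
When the $\lambda$'s involved are nonzero, each expression vanishes if and only if the corresponding equation in~\eqref{eq:field} holds for the quotients $y_v/\lambda_v$.

\paragraph{The parity system.}
Addition and multiplication by constants in $\F_q$ are $\F_2$-linear. Apart from these operations, $E_v$ can be evaluated with $36$ multiplications. For each of them we introduce $R=O(b)$ new Boolean variables $c_1,\dots,c_R$, and use $\sum_ic_i\omega_i$ as the value of the product, with $R$ and $\omega_i$ as in Theorem~\ref{thm:CC}. In this way all intermediate values, including the final value of each expression, become $\F_2$-linear functions of the Boolean variables. The constraints are as follows.
\begin{enumerate}
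\item[(a)] For each $v$ and each $i\in[b]$, the $i$th coordinate of $\lambda_v$ equals $Q_i(u_v)$.
\item[(b)] For each multiplication, with operands $x$ and $x'$, and each $i\in[R]$, we have $c_i=\varphi_i(x)\psi_i(x')$.
\item[(c)] Each of the $b$ coordinates of each final value $E_0,E_1,\dots,E_m$ is zero.
\end{enumerate}
In (a), the function $Q_i$ is the indicator of a $3$-clause being false, so it depends on three variables. Hence every constraint is a predicate of at most four parities. We have obtained a parity system with $n=\Theta(mb)=\Theta(m\log m)$ variables and $O(n)$ constraints.

\paragraph{The refutation.}
For $t=M,M-1,\dots,0$ in turn, list all partial assignments to a single pair $(u_v,y_v)$, for any $v\in[m]$, that satisfy $y_v=\theta_tQ(u_v)$. Finish with the empty assignment. The list has length $m(M+1)2^\ell+1=m^{O(1)}$.

For an entry $\rho_i$ belonging to $v$ and $t$, let $V_i$ consist of $u_{v'},\lambda_{v'},y_{v'}$ for all $v'$ in the scope of $v$, together with the variables introduced for $E_v$. These are $O(b)$ Boolean variables. Suppose that an extension of $\rho_i$ to $V_i$ violates no constraint mentioning only variables in $V_i$. By (a), the $\lambda$'s are correct and hence nonzero. By (b) and (c), the expression $E_v$ evaluates to zero. Now~\eqref{eq:successor} shows that $t<M$ and that $y_{v'}=\theta_{t+1}Q(u_{v'})$ for some $v'\in\Gamma(v)$. So the assignment extends an earlier entry.

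For the empty assignment we use the variables $u_1,\lambda_1,y_1$. Here (a) and the constraints on $E_0$ force $y_1=\theta_0Q(u_1)$, which is again an earlier entry. This gives a refutation of width $O(\log m)$.

\paragraph{The design.}
For $s\in\F_q^m$ and $u=(u_1,\dots,u_m)$, let $z(s,u)\in\F_2^n$ be the assignment with the given $u_v$, with $\lambda_v=Q(u_v)$ and $y_v=\lambda_vs_v$, and with the remaining variables determined by (b). Define a measure $\xi$ on $\F_2^n$ by
\begin{equation}
\label{eq:design}
\xi(g)=\sum_s\mu(s)\sum_u\Bigl(\prod_{v}\eta(u_v)\Bigr)\,g\bigl(z(s,u)\bigr).
\end{equation}
Then $\xi(1)=\mu(1)\eta(1)^m=1$. We show that $\xi$ is a design of degree $D=\lfloor de/225\rfloor$, which is $\Omega(n)$.

The constraints (a) and (b) hold at every point $z(s,u)$, so we need only consider a constraint $j$ of type~(c). Let $C$ be the constraint of $\Cnt(H,M)$ from which it comes, and let $S$ be the scope of $C$. The value $I_j(z(s,u))$ depends only on $s_v$ and $u_v$ for $v\in S$, and it is zero whenever $s$ satisfies $C$.

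The expressions $E_v$ have degree $25$, and $Q$ has degree at most $3$. So at the points $z(s,u)$, each Boolean variable is given by a fixed polynomial of degree at most $75$ in the coordinates of the $u_v$ and $y_v$. It therefore suffices to prove that $\xi(I_j\,p)=0$ when
\[
p=\prod_vp_v(u_v,y_v)
\]
is a product of at most $75D$ such coordinates. For this $p$, the sum over $u$ in~\eqref{eq:design} factors as
\begin{equation}
\label{eq:factor}
\xi(I_j\,p)=\sum_s\mu(s)\,G(s)\prod_{v\notin S}G_v(s_v),
\qquad\text{where}\quad
G_v(s_v)=\sum_{u_v}\eta(u_v)\,p_v\bigl(u_v,Q(u_v)s_v\bigr).
\end{equation}
Here $G$ depends only on the variables in $S$, and vanishes whenever $C$ is satisfied.

We claim that $G_v$ is constant if $p_v$ has degree at most $e/3$. This is clear if $p_v$ contains no coordinate of $y_v$. Suppose that it contains one, and fix $s_v$. Every coordinate of $Q(u_v)s_v$ is an $\F_2$-linear combination of $Q_1(u_v),\dots,Q_b(u_v)$. Hence $p_v(u_v,Q(u_v)s_v)$ is a sum of terms $Q_i\,p'$ with $\deg p'\le e$. By Corollary~\ref{cor:shell}, we get $G_v(s_v)=0$ for every $s_v$, which proves the claim.

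At most $75D/(e/3)\le d$ of the $p_v$ have degree greater than $e/3$. So the function to which $\mu$ is applied in~\eqref{eq:factor} depends only on the scope of $C$ and at most $d$ other variables, and it vanishes whenever $C$ is satisfied. Lemma~\ref{lem:technical} gives $\xi(I_j\,p)=0$, as required.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclusion}

We have shown that a function with polynomial-size monotone circuits can require monotone formulas of size $2^{\Omega(N)}$ and monotone depth $\Omega(N)$. Both bounds are optimal up to the constants. The construction can be viewed as recycling the variables of a pebbling formula along an expander, in a form regular enough that the clauses can be merged too.

One open problem is how small the circuits can be. Since size $s$ implies depth $O(s/\log s)$~\cite{PV76,DT85}, a function of linear monotone depth needs circuits of size $\Omega(N\log N)$. We do not know whether this size can be attained, or even size $N^{1+\varepsilon}$ for every $\varepsilon>0$.

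A second problem concerns the field. Our rank estimate depends on the characteristic being the same as that of the parities in the constraints. It would be interesting to find a single function in $\mathsf{mP}$ that requires monotone span programs of size $2^{\Omega(N)}$ over all fields, including those of characteristic zero.

Finally, our parities can involve $\Theta(\log n)$ variables. This costs nothing in the monotone function, but the direct translation of our system into CNF has polynomial rather than linear size. Our argument thus does not decide whether a $3$-CNF formula with $O(n)$ clauses can have polynomial-size resolution refutations and still require Nullstellensatz degree $\Omega(n)$.

\appendix

\section{Appendix}
\label{app}

The three arguments below are standard. We include them so that our parameters can be checked.

\begin{proof}[Proof of Lemma~\ref{lem:CLP}]
We first show that $\zeta$, viewed as a function, is zero or has degree less than $n-D$. Otherwise, let $\prod_{i\in S}z_i$ be a monomial of $\zeta$ of largest degree, so that $|S|\ge n-D$, and put $p=\prod_{i\notin S}z_i$. The sum of a function over $\F_2^n$ is the coefficient of $z_1\cdots z_n$ in its multilinear form. For the product of $\zeta$ and $p$ this coefficient is $1$. Hence $\zeta(p)=1$, although $\deg p\le D$.

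Now expand $\zeta(a+a')$ as a multilinear polynomial in $a$ and $a'$. Each monomial has degree at most $(n-D)/2$ in at least one of the two groups of variables. Collecting terms according to this low-degree factor, we write the matrix as a sum of at most
\[
2\sum_{i\le(n-D)/2}\binom ni\le2^{n+1}\exp\bigl(-D^2/(2n)\bigr)
\]
matrices of rank at most one. The last step is Hoeffding's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expander}]
Let each node choose $12$ out-neighbours independently and uniformly at random. If a set $S$ of size $j$ has $|\Gamma(S)|<10j$, then at least $2j$ of its $12j$ choices repeat an earlier one. This has probability at most $2^{12j}(12j/m)^{2j}$. There are at most $(3m/j)^j$ sets of size $j$, so the probability that one of them fails is at most $(cj/m)^j$, where $c=3\cdot2^{12}\cdot144$. For $\varepsilon=1/(4c)$, the sum of these bounds over $1\le j\le\varepsilon m$ is at most $1/3$.

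Fix a graph in which no such set fails, and add edges until every node has $12$ distinct out-neighbours. Adding edges cannot decrease $|\Gamma(S)|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
Start from $W=S$. As long as some node $v\notin T(W)$ has at least $5$ out-neighbours in $W$, add the scope of $v$ to $W$. Every closed superset of $S$ contains all nodes added in this way, so the process ends with the smallest closed superset.

Each step handles a different node and enlarges $W$ by at most $8$ nodes. After $j\le r$ steps, $W$ contains all out-neighbours of $j$ distinct nodes. Hence $10j\le|S|+8j$, that is, $j\le|S|/2$. Since $\lfloor|S|/2\rfloor+1\le r$, the process stops within $|S|/2$ steps, and at that point $|W|\le5|S|$.
\end{proof}

\end{document}
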